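\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\ba{{\mathbf a}}
\def\e{\varepsilon}
\def\n{\nabla}
\def\p{\partial}
\def\W{\Omega}
\def\sm{\setminus}
\def\cc{\subset\subset}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Degenerate and two-plane points]{Degenerate points and two-plane points of non-minimizing Bernoulli free boundaries}
\author{Claude}
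\date{Autonomous unpublished manuscript}

\begin{abstract}
Kriventsov and Weiss proved that the free boundary of a variational solution of the one-phase Bernoulli problem is $\cH^{n-1}$-rectifiable and has locally finite measure. They suggested that the degenerate points, where $u(x+r\cdot)/r\to0$, should have codimension two.

We prove this in sharp form: the degenerate set is closed, countably $\cH^{n-2}$-rectifiable, and of locally finite $\cH^{n-2}$-measure. At every other free boundary point of full density, the blow-ups converge at a power rate to a unique two-plane solution $\theta|y\cdot\nu|$, and these points lie locally on a $C^{1,\gamma}$ hypersurface. If $\theta\ne1$, the solution is locally the absolute value of a harmonic function, so the free boundary is analytic there.

No minimality or stability is assumed. The results apply to limits of classical solutions and of the singularly perturbed problem.
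\end{abstract}
\maketitle

\section{Introduction}

The one-phase Bernoulli problem asks for a function $u\ge0$ on an open set $\W\subset\R^n$, $n\ge2$, which is harmonic in $\{u>0\}$ and satisfies $|\n u|=1$ on $\p\{u>0\}$. It is the Euler--Lagrange equation of the energy $\int(|\n u|^2+\chi_{\{u>0\}})$ of Alt and Caffarelli \cite{AC}. Minimizers grow linearly away from each free boundary point, and their zero set has positive density there. General critical points may have neither property.

A class of critical points which is closed under limits is that of \emph{variational solutions}. These are pairs $(u,\chi)$, where $u\geq 0$ is Lipschitz and harmonic where positive and $\chi\ge\chi_{\{u>0\}}$ takes values in $\{0,1\}$, such that
\begin{equation}\label{eq:stat}
\int\big((|\n u|^2+\chi)\dvg\xi-2\n u\cdot D\xi\n u\big)=0\qquad\text{for all }\xi\in C^{0,1}_c(\W;\R^n).
\end{equation}
The new phenomena occur on the set $\Sigma^H$ of free boundary points at which $\{\chi=1\}$ has density one. This set contains the \emph{degenerate set} $\Sigma_z$, where $u(x+r\cdot)/r\to0$. It also contains the set $\Sigma_{**}$ of \emph{two-plane points}, where
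\[
u(y)=\theta(x)|(y-x)\cdot\nu(x)|+o(|y-x|)
\]
for some $\theta(x)>0$ and some unit vector $\nu(x)$. Answering questions left open in \cite{W03}, Kriventsov and Weiss proved the following.

\begin{theorem}[{\cite[Theorem 1.2]{KW}}]\label{thm:KW}
Let $(u,\chi)$ be a variational solution on a connected open set, with $u\not\equiv0$. Then $\chi=\chi_{\{u>0\}}$ a.e., the set $\p\{u>0\}$ is countably $\cH^{n-1}$-rectifiable and of locally finite $\cH^{n-1}$-measure, and
\[
\Delta u=\cH^{n-1}\mres\p^*\{u>0\}+2\theta\,\cH^{n-1}\mres\Sigma_{**}.
\]
At $\cH^{n-1}$-a.e.\ $x\in\p\{u>0\}\sm\p^*\{u>0\}$, the functions $u(x+r\cdot)$, normalized in $L^2(\p B_1)$, converge to a multiple of $|y\cdot\nu(x)|$.
\end{theorem}

Because of the normalization, the last assertion does not distinguish $\Sigma_z$ from $\Sigma_{**}$, and the theorem leaves open whether $\cH^{n-1}(\Sigma_z)=0$. In \cite[Section 3.1]{KW} it is suggested that $\Sigma_z$ should have codimension two. Our main theorem confirms this and describes the rest of $\Sigma^H$.

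\begin{theorem}\label{thm:main}
Let $(u,\chi)$ be a variational solution on $\W$. Then $\Sigma^H=\Sigma_z\cup\Sigma_{**}$, and:
\begin{enumerate}
\item[(i)] $\Sigma_z$ is relatively closed, countably $\cH^{n-2}$-rectifiable, and has locally finite $\cH^{n-2}$-measure. If $n=2$, it is locally finite.
\item[(ii)] Outside a set of Hausdorff dimension at most $n-3$ (empty if $n=2$), the frequency $N_x(0+)$ of a point $x\in\Sigma_z$ belongs to $\{\frac32,2,\frac52,\dots\}$.
\item[(iii)] Each point of $\Sigma_{**}$ has a neighborhood $U$ such that, for some $\gamma>0$ and $C<\infty$,
\[
\big|u(y)-\theta(x)|(y-x)\cdot\nu(x)|\big|\le C|y-x|^{1+\gamma}\qquad\text{for all }x\in\Sigma^H\cap U,\ y\in U.
\]
The set $\Sigma^H\cap U$ is contained in a $C^{1,\gamma}$ hypersurface, and $\theta$ is positive and $C^{0,\gamma}$ on $\Sigma^H\cap U$.
\item[(iv)] If $x\in\Sigma_{**}$ and $\theta(x)\ne1$, then $u=|h|$ near $x$ for a harmonic function $h$ with $\n h(x)\ne0$. In particular, the whole free boundary is an analytic hypersurface near $x$.
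\end{enumerate}
\end{theorem}

The frequency is defined in Section \ref{sec:known}. The dimension in (i) is optimal, each frequency in (ii) occurs, and (iv) is false for $\theta=1$; see Section \ref{sec:examples}. Near points with $\theta=1$ we obtain (iii), but no description of the reduced boundary.

As a first application, we can improve the exceptional set in Theorem \ref{thm:KW}.

\begin{corollary}\label{cor:main}
For every variational solution, the set $\p\{u>0\}\sm(\p^*\{u>0\}\cup\Sigma_{**})$ is countably $\cH^{n-2}$-rectifiable and has locally finite $\cH^{n-2}$-measure. The measures $\Delta u$ and $\cH^{n-1}\mres\p\{u>0\}$ are mutually absolutely continuous.
\end{corollary}

The second application concerns the two limiting procedures studied in \cite{KW}.

\begin{corollary}\label{cor:limits}
Let $u$ be a locally uniform limit either of uniformly Lipschitz classical solutions of the Bernoulli problem, or of uniformly bounded nonnegative solutions of $\Delta u_\e=\e^{-1}\beta(u_\e/\e)$ as $\e\to0$. Here $\beta$ is Lipschitz, positive on $(0,1)$, zero elsewhere, and has integral $\frac12$. Then Theorem \ref{thm:main} and Corollary \ref{cor:main} hold for $u$, and $\theta\le1$ at every point of $\Sigma_{**}$.
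\end{corollary}

Restrepo \cite[Theorem 1.1]{R} recently showed that a H\"older continuous $W^{1,2}_{\rm loc}$ function satisfying the other conditions in the definition of a variational solution is locally Lipschitz. Our results therefore hold under that weaker assumption.

When $\chi\equiv1$, the problem belongs to the theory of segregated harmonic functions; see Caffarelli--Lin \cite{CL} and Tavares--Terracini \cite{TT}. Alper \cite{A} proved rectifiability and finite $\cH^{n-2}$-measure for the singular set of optimal partitions. In that theory, a solution close to $|x_n|$ has a smooth interface. Here, a solution close to $\theta|x_n|$ may have a zero set made of many small holes, and near degenerate points the normalized solutions satisfy no known uniform continuity estimate. Two-plane profiles have been analyzed for two-phase minimizers in \cite{DSV} and for stable solutions in \cite{CFFS}. The uniqueness theorems for non-minimizing solutions in \cite{ERZ,CV} concern cones with an isolated singularity. Degenerate stagnation points of planar water waves were studied by Varvaruca and Weiss \cite{VW}, who introduced a frequency formula of the type used here.

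The main obstacle to (i) is the set of degenerate points of frequency one, on which the usual dimension reduction gives nothing. We do not exclude such points. Instead, we bound the Weiss energy at a point of $\Sigma^H$ by the failure of $u$ to be homogeneous and invariant in $n-2$ directions (Theorem \ref{thm:loj}). The constant is purely dimensional, so the inequality is unaffected by degeneracy. It forces power decay of the Weiss energy outside a set of dimension $n-3$, and such decay is impossible at a degenerate point of frequency one. The points of frequency at least $\frac32$ are then treated by the method of Naber and Valtorta \cite{NV}, in the spirit of \cite{DMSV,KW}. For (iv), we prove a monotonicity formula in coordinates adapted to a harmonic function $h$. It allows us to correct $h$ so that the distance from $u$ to $|h|$ decreases superlinearly, and we iterate on domains which shrink by a summable amount.

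Several ideas are borrowed. Combining a monotonicity formula with a dilation normal to the spine is due to Simon \cite{S}, and the use of the radial term to control the height goes back to Hardt and Simon \cite{HS}. The counting of scales in Lemma \ref{lem:count} follows Cheeger and Naber \cite{CN}. The use of the sign of the Laplacian for compactness goes back to Delort \cite{De} and Evans--M\"uller \cite{EM}, and was applied to planar free boundaries in \cite{VW}. A different one-sided bound for the stress of a Newtonian potential appears in \cite[Proposition 5.1]{L}. We prove the strong convergence predicted in \cite[Conjecture 5.2]{KW} only for approximately two-dimensional sequences, which suffices for our purposes.

Section \ref{sec:prelim} contains examples and the facts we use from \cite{KW}. Section \ref{sec:mono} develops the monotonicity formula in adapted coordinates, and Section \ref{sec:blowup} classifies approximately two-dimensional blow-ups. Section \ref{sec:core} proves a harmonic approximation lemma and the inequality for the Weiss energy. Parts (i) and (ii) of Theorem \ref{thm:main} are proved in Section \ref{sec:deg}, parts (iii) and (iv) in Section \ref{sec:two}, and the corollaries in Section \ref{sec:app}.

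\section{Notation}

We write $y=(y',y_n)$, $v_n=\p_nv$, and $\n'$, $\dvg'$ for the operators in $y'$. For a linear subspace $L$, $\n_Lu$ is the orthogonal projection of $\n u$ onto $L$. Integrals over hypersurfaces are taken with respect to $\cH^{n-1}$. We set $u_{x,r}=u(x+r\cdot)/r$.

Points $x_0,\dots,x_{n-2}$ are \emph{$t$-independent} if each $x_i$ with $i\ge1$ has distance at least $t$ from the affine span of its predecessors. Let $\rho\in(0,1)$. A subset of $B_r(z)$ which does not contain $n-1$ points that are $\rho r$-independent lies within $\rho r$ of an affine $(n-3)$-plane, and is empty if $n=2$. It can therefore be covered by $C(n)\rho^{3-n}$ balls of radius $\rho r$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Examples}\label{sec:examples}
The following solutions, all discussed in \cite[Section 3.1]{KW}, show the limits of our results.
\begin{itemize}
\item For each integer $j\ge3$, $u=|\mathrm{Re}\,(x_1+ix_2)^{j/2}|$ is a variational solution with $\chi\equiv1$. Its degenerate set is an $(n-2)$-plane, on which the frequency is $j/2$.
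\item Near the origin of $\R^2$, $u=(-\log|x-e_1|)_++(-\log|x+e_1|)_+$ is a variational solution. The origin is a two-plane point with $\theta=1$, and $\{u=0\}$ has positive measure in each of its neighborhoods.
\item For $\theta\in(0,1)$, the function $\theta|x_2|$ is a limit of rescalings of the periodic classical solutions of \cite{BSS}, whose zero sets are rows of convex holes. Closeness to a two-plane solution is thus not enough for the conclusion of (iv). One must use the presence of a point of $\Sigma^H$.
\end{itemize}

\subsection{Variational solutions and monotonicity formulas}\label{sec:known}
A pair $(u,\chi)$ is a \emph{variational solution with constant $C_V$} if $u\in C^0(\W)\cap C^2(\{u>0\})$ is nonnegative with $|\n u|\le C_V$, the function $\chi:\W\to\{0,1\}$ is Borel with $\chi\ge\chi_{\{u>0\}}$ a.e., and \eqref{eq:stat} holds. The rescaling $(u_{x,r},\chi(x+r\cdot))$ preserves this class. For $B_r(x)\cc\W$, put
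\[
H_x(r)=r^{-n-1}\int_{\p B_r(x)}u^2,\qquad W_x(r)=r^{-n}\int_{B_r(x)}(|\n u|^2+\chi-1)-H_x(r).
\]
Thus $W$ is the energy of Weiss \cite{W98} minus $|B_1|$. At free boundary points $H_x(r)>0$, and we define the frequency and the volume term by
\[
N_x(r)=1+\frac{W_x(r)}{H_x(r)},\qquad V_x(r)=\frac{1}{r^nH_x(r)}\int_{B_r(x)}(1-\chi).
\]
We abbreviate $\cD_x(r)=N_x(20r)-N_x(r)$.

\begin{proposition}[\cite{KW}]\label{prop:known}
Variational solutions have the following properties.
\begin{enumerate}
\item[(a)] $u$ is subharmonic, harmonic in $\{u>0\}$, and $\Delta u^2=2|\n u|^2$. A locally bounded sequence of solutions with a common constant $C_V$ has a subsequence converging to a variational solution, with $u_k\to u$ locally uniformly and in $W^{1,2}_{\rm loc}$, and $\chi_k\to\chi$ in $L^1_{\rm loc}$.
\item[(b)] $W_x$ and $H_x$ are locally absolutely continuous. With $f_x(y)=(y-x)\cdot\n u(y)-u(y)$,
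\begin{align}
W_x'(r)&=2r^{-n-2}\int_{\p B_r(x)}f_x^2,\label{eq:W}\\
\tfrac r2H_x'(r)&=r^{-n-1}\int_{\p B_r(x)}uf_x=W_x(r)+r^{-n}\int_{B_r(x)}(1-\chi).\label{eq:H}
\end{align}
If $u(x)=0$, then $W_x(0+)=-\lim_{r\to0}r^{-n}\int_{B_r(x)}(1-\chi)$. The set $\Sigma^H$ is relatively closed and contains $\Sigma_z$.
\item[(c)] For $x\in\Sigma^H$, the function $N_x\ge1$ is nondecreasing, and
\begin{equation}\label{eq:N}
N_x'(r)\ge\frac{2}{r^{n+2}H_x(r)}\int_{\p B_r(x)}\big((y-x)\cdot\n u-N_x(r)u\big)^2.
\end{equation}
If $N_x(2r)\le N_+$, then $H_x(2r)\le CH_x(r)$ and $V_x(r)^2\le C(N_x(2r)-N_x(r))$, with $C=C(n,N_+)$.
\item[(d)] If $x_0,x_1\in\Sigma^H$, $|x_0-x_1|<2$, $B_{50}(x_i)\cc\W$ and $N_{x_i}(50)\le N_+$, then
\[
|N_{x_0}(1)-N_{x_1}(1)|^2+\frac1{H_{x_0}(1)}\int_{B_{18}(x_0)\sm B_4(x_0)}|\n u\cdot(x_1-x_0)|^2\le C(n,N_+)\big(\cD_{x_0}(1)+\cD_{x_1}(1)\big).
\]
\end{enumerate}
\end{proposition}

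In the numbering of \cite{KW}, (a) is contained in Proposition 3.2, Lemma 3.3, the proof of Theorem 9.3 and Remark 9.4. Part (b) comes from Propositions 3.4 and 3.5 with their proofs, and Lemma 8.1. Part (c) is Lemma 4.1, Remark 4.2, and Lemmas 4.3 and 4.5. Part (d) is Lemma 6.2, applied as in the proof of Theorem 6.1.

For $x\in\Sigma^H$ we have $W_x(0+)=0$, so $W_x\ge0$ and $H_x$ is nondecreasing. By subharmonicity, $x\in\Sigma_z$ if and only if $H_x(0+)=0$. Also, \eqref{eq:W} says that $\|\p_ru_{x,r}\|^2_{L^2(\p B_1)}=W_x'(r)/2r$. Hence
\begin{equation}\label{eq:cauchy}
\|u_{x,r}-u_{x,s}\|^2_{L^2(\p B_1)}\le W_x(r)\qquad\text{for }x\in\Sigma^H,\ r/2\le s\le r.
\end{equation}

The next fact is well known; compare \cite{TT,R}.

\begin{lemma}\label{lem:cones}
If $(u,1)$ is a variational solution on $\R^n$ and $u\not\equiv0$ is one-homogeneous, then $u=|b\cdot y|$ for some $b\in\R^n$.
\end{lemma}

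\begin{proof}
If $u(z)=0$, then $W_z(0+)=0$, while $W_z(r)=W_{z/r}(1)\to W_0(1)=0$ as $r\to\infty$. So $f_z=0$ and $z\cdot\n u=f_0-f_z=0$. The zero set is therefore a linear subspace along which $u$ is invariant. If its codimension were at least two, it would be removable, contradicting the strong minimum principle. So $u$ is linear on each side of a hyperplane, and \eqref{eq:stat} makes the two slopes equal.
\end{proof}

\section{The monotonicity formula in adapted coordinates}\label{sec:mono}

Call $h\in C^\infty(\R^n)$ \emph{$\e$-admissible} if $h(0)=0$ and $\|h-x_n\|_{C^8(\R^n)}\le\e$. We always assume that $\e\geq0$ is less than a small dimensional constant.

\begin{lemma}\label{lem:coord}
To each $\e$-admissible $h$ one can assign a diffeomorphism $\Psi=\Psi_h$ of $B_3$ onto its image such that $\Psi(0)=0$, $h\circ\Psi=y_n$, and
\[
\|\Psi_h-\mathrm{id}\|_{C^4}\le C\e,\qquad\|\Psi_h-\Psi_{\hat h}\|_{C^0}\le C\|h-\hat h\|_{C^8}.
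\]
If $h$ is harmonic in $\Psi(B_R)$, there is a constant $b=1+O(\e)$ such that, on $B_R$ and for any $\hat f=f\circ\Psi$,
\[
|\n f|^2\,dx=b\,(\hat f_n^2+a\n'\hat f\cdot\n'\hat f)\,dy,\qquad dx=b\,m\,dy.
\]
Here $a(y)$ is symmetric, $a(0)=I$, and $\|a-I\|_{C^1}+\|m-1\|_{C^1}\le C\e$. In particular, $D\Psi(0)$ is conformal.
\end{lemma}

\begin{proof}
Parametrize $\{h=0\}$ as a graph $\Psi(y',0)$, and extend $\Psi$ by solving $\p_n\Psi=(\n h/|\n h|^2)\circ\Psi$. Then $h\circ\Psi=y_n$, so $\p_i\Psi\perp\p_n\Psi$ for $i<n$. The Dirichlet density thus has the form $b(y)\hat f_n^2+\tilde a(y)\n'\hat f\cdot\n'\hat f$.

We reparametrize $y'$ twice. Replacing $y_1$ by $\int_0^{y_1}b(s,y_2,\dots,y_{n-1},0)\,ds$ makes $b=1$ on $\{y_n=0\}$. The linear change given by $\tilde a(0)^{1/2}$ keeps $b$ constant there and makes $\tilde a(0)=b(0)I$. The estimates follow from the implicit function theorem and smooth dependence for ordinary differential equations. Finally, $\Delta h=0$ reads $\p_nb=0$, so $b$ is constant on $B_R$.
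\end{proof}

By the \emph{standard setting} we mean the following. We have a variational solution with $0\in\Sigma^H$, numbers $\theta>0$ and $R\in[\frac12,2]$, and an $\e$-admissible $h$ which is harmonic in $\Psi(B_R)\cc\W$. On $B_R$ we define
\begin{gather*}
v=\theta^{-1}u\circ\Psi,\qquad w=v-|y_n|,\qquad\tilde w=\sgn(y_n)\,w,\qquad q=v-y_nv_n=w-y_nw_n,\\
A=a\n'v\cdot\n'v,\qquad P=\theta^{-2}m\,(1-\chi\circ\Psi),\qquad F=v_n^2+A-P.
\end{gather*}
The \emph{flat case} is $h=x_n$, $\Psi=\mathrm{id}$, $\e=0$. It is the only case needed before Section \ref{sec:analytic}.

Let $\ba=\mathrm{diag}(a,1)$ and $\cL=\dvg(\ba\n\,\cdot\,)$. Then $\mu=\cL v$ is a nonnegative measure supported on $\{v=0\}$, and
\begin{equation}\label{eq:outer}
\cL v^2=2(v_n^2+A).
\end{equation}
Stationarity under domain variations does not depend on the coordinates. Applied to $\int F\,dy$, it gives
\begin{equation}\label{eq:inner}
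\int\Big(2\sum_i\p_iv\;\ba\n v\cdot\n\xi^i-F\dvg\xi-\cR\cdot\xi\Big)=0\qquad\text{for }\xi\in C^{0,1}_c(B_R;\R^n),
\end{equation}
where $\cR_i=(\p_ia)\n'v\cdot\n'v-P\,\p_i\log m$. The advantage of these coordinates is that $|\cR|\le C\e(A+P)$, with no contribution from $v_n$.

\begin{lemma}\label{lem:identities}
In the standard setting, let $X=y'\cdot\n'v$, $Y=y'\cdot a\n'v$, and
\[
\widetilde W(r)=r^{-n}\int_{B_r}F-r^{-n-1}\int_{\p B_r}v^2.
\]
Then $\widetilde W(0+)=0$, and for a.e.\ $r<R$,
\begin{gather}
\widetilde W'(r)=2r^{-n-2}\int_{\p B_r}(X-q)(Y-q)+r^{-n-1}\int_{B_r}y\cdot\cR,\label{eq:mono}\\
r^n\widetilde W(r)+\int_{B_r}(2A+y_n\cR_n)=\frac1r\int_{\p B_r}\big(2qY-q^2+y_n^2(A-P)\big).\label{eq:tilt}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda$ be the conformal factor of $D\Psi(0)$. As $u$ is Lipschitz, $\widetilde W(r)=\lambda^2\theta^{-2}W_0(\lambda r)+O(r)\to0$.

Put $Z=y\cdot\ba\n v=v-q+Y$. We use \eqref{eq:outer}, and \eqref{eq:inner} with the fields $y_ne_n$ and $y$, each with radial cutoffs tending to $\chi_{B_r}$. For a.e.\ $r$ this gives
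\begin{align*}
\int_{B_r}2(v_n^2+A)&=\frac1r\int_{\p B_r}2vZ,\\
\int_{B_r}(2v_n^2-F-y_n\cR_n)&=\frac1r\int_{\p B_r}\big(2(v-q)Z-y_n^2F\big),\\
\int_{B_r}\big(2(v_n^2+A)-nF-y\cdot\cR\big)&=\frac1r\int_{\p B_r}\big(2(v-q+X)Z-r^2F\big).
\end{align*}
The first identity minus the second is \eqref{eq:tilt}, because $y_n^2v_n^2=(v-q)^2$ and $2qZ+(v-q)^2-v^2=2qY-q^2$. The third minus the first is
\[
r\int_{\p B_r}F-n\int_{B_r}F=\frac2r\int_{\p B_r}(X-q)Z+\int_{B_r}y\cdot\cR.
\]
The derivative of $r^{-n-1}\int_{\p B_r}v^2$ is $2r^{-n-2}\int_{\p B_r}(X-q)v$. Since $Z-v=Y-q$, \eqref{eq:mono} follows.
\end{proof}

In the flat case, $2qY-q^2+y_n^2A\le Y^2+y_n^2A\le r^2|\n'v|^2$. So for $x\in\Sigma^H$, any unit vector $e$, and a.e.\ $r$,
\begin{equation}\label{eq:twodir}
W_x(r)\le r^{1-n}\int_{\p B_r(x)}\big(|\n u|^2-(\p_eu)^2\big).
\end{equation}

We also need an averaged form of \eqref{eq:tilt}. Let $\eta=\eta(|y|)\ge0$ be Lipschitz, nonincreasing, and supported in $B_R$. Multiply \eqref{eq:tilt} by $-(\eta^2)'(r)$, integrate in $r$, and use $|Y|\le C|y|\sqrt A$ and Young's inequality. The result is
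\begin{multline}\label{eq:cacc}
\int_0^R2\eta|\eta'|\,r^n\widetilde W\,dr+\int\Big(\eta^2A+\frac{2\eta|\eta'|}{|y|}y_n^2P\Big)\\
\le C\int|\eta'|^2(w^2+y_n^2|\n w|^2)+C\e\int\eta^2|y|(A+P),
\end{multline}
with $C=C(n)$.

\section{Analysis of two-dimensional blow-ups}\label{sec:blowup}

The gradient of a subharmonic function is controlled, up to lower order terms, by any $n-1$ of its components.

\begin{lemma}\label{lem:sub}
Let $w\in W^{1,2}(B_{2r})$ be subharmonic. Let $e$ be a unit vector field on $B_{2r}$ which stays within $\frac14$ of a fixed unit vector, and let $\Pi=I-e\otimes e$. Then
\[
\int_{B_r}|\n w|^2\le C(n)\int_{B_{2r}}\big(|\Pi\n w|^2+r^{-2}w^2\big).
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$, that the fixed vector is $e_n$, and, by mollification, that $w$ is smooth. Let $\Gamma$ be the fundamental solution, $\Delta\Gamma=\delta_0$, and set
\[
K(x)=x_n\p_n\Gamma(x)=\frac{x_n^2}{|\p B_1|\,|x|^n}\ge0,\qquad\cK(f,g)=\iint K(x-y)f(x)g(y)\,dx\,dy.
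\]
For $z\in C_c^\infty(B_2)$, symmetry and integration by parts give
\[
\cK(\Delta z,\Delta z)=2\int x_nz_n\Delta z=\int(|\n'z|^2-z_n^2).
\]
The kernel $K$ is homogeneous of degree $2-n$ and smooth away from $0$. So $K$ and $\n K$ are locally integrable, and convolution with $D^2K$ is bounded on $L^2$. For functions and fields supported in $B_2$, it follows that
\[
|\cK(f_0+\dvg f_1,\,g_0+\dvg g_1)|\le C(\|f_0\|_2+\|f_1\|_2)(\|g_0\|_2+\|g_1\|_2).
\]

Take $z=\zeta w$, where $\zeta\ge0$ is a cutoff equal to $1$ on $B_1$. With $g=2\dvg(w\n\zeta)-w\Delta\zeta$ we have $\Delta z-g=\zeta\Delta w\ge0$. Hence
\[
0\le\cK(\Delta z-g,\Delta z-g)\le\int(|\n'z|^2-z_n^2)+C\|\n z\|_2\|w\|_2+C\|w\|_2^2.
\]
Thus $\|\n z\|_2\le2\|\n'z\|_2+C\|w\|_2$. Since $|\n'z|\le|\Pi\n z|+\frac14|\n z|$, the lemma follows.
\end{proof}

Given a subspace $L$ of dimension $n-2$, we use polar coordinates $(\varrho,\vartheta)$ on $L^\perp$, and write $e_\vartheta$ for the angular unit vector.

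\begin{theorem}\label{thm:planar}
Let $(u_k,\chi_k)$ be variational solutions, with arbitrary constants, on a ball $B$ centered at $0$. Let $c_k>0$ be such that $v_k=u_k/c_k$ is bounded in $L^2(B)$. Assume that for some $N\ge1$ and some subspace $L$ of dimension $n-2$,
\[
\int_B\big(|x\cdot\n v_k-Nv_k|^2+|\n_Lv_k|^2+c_k^{-2}(1-\chi_k)\big)\to0.
\]
Then a subsequence converges strongly in $W^{1,2}_{\rm loc}(B)$ to a function $v$. Either $v=0$, or $2N\in\N$ and $v=c\varrho^N|\sin N(\vartheta-\vartheta_0)|$.
\end{theorem}

\begin{proof}
By Caccioppoli's inequality, a subsequence converges weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit is nonnegative, subharmonic, and of the form $v=\varrho^Ng(\vartheta)$. As $g''+N^2g\ge0$, both $g$ and $v$ are Lipschitz.

Let $\Pi=I-e_\vartheta\otimes e_\vartheta$. The hypothesis gives $\Pi\n v_k\to\Pi\n v$ in $L^2_{\rm loc}(B\sm L)$. Let $\lambda$ be a weak limit of the measures $|\n(v_k-v)|^2dx$. On a ball $B_{2r}(z)\cc B$ with $r\le d(z,L)/20$, apply Lemma \ref{lem:sub} to $v_k$ minus an affine function. Passing to the limit and using Poincar\'e's inequality, we get
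\[
\lambda(B_r(z))\le C\min_{p\in\R^n}\int_{B_{2r}(z)}|\n v-p|^2.
\]
So $\lambda$ is absolutely continuous on $B\sm L$, with density zero at the Lebesgue points of $\n v$. The convergence is therefore strong away from $L$.

We may now pass to the limit in $\Delta v_k^2=2|\n v_k|^2$ and in \eqref{eq:stat} on $B\sm L$. The first identity shows that $g''+N^2g=0$ on $\{g>0\}$. The second shows that $(\p_zv)^2$ is holomorphic in $z=\varrho e^{i\vartheta}\ne0$. If $v\ne0$, homogeneity forces $2N\in\N$ and $(\p_zv)^2=c'z^{2N-2}$, so $g'^2+N^2g^2$ is a.e.\ equal to a positive constant. Hence $\{g=0\}$ is a null set, and $g$ consists of sine arches of length $\pi/N$ and equal height. This is the stated form.

This $v$ satisfies $\Delta v^2=2|\n v|^2$ on all of $B$. So for $\zeta\in C_c^\infty(B)$,
\[
\int\zeta|\n v_k|^2=\frac12\int v_k^2\Delta\zeta\to\frac12\int v^2\Delta\zeta=\int\zeta|\n v|^2,
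\]
and the convergence is strong across $L$ as well.
\end{proof}

Define
\[
S=\{x\in\Sigma^H:N_x(0+)\ge\tfrac32\}.
\]
This set is relatively closed, since $N_x(0+)$ is an infimum of continuous functions on $\Sigma^H$. By \eqref{eq:H} we have $rH_x'\ge H_x$ on $S$, so $S\subset\Sigma_z$.

\begin{lemma}\label{lem:span}
Given $N_+,\rho,\eta>0$, there is $\delta>0$ with the following property. Let $B_{60r}(z)\subset\W$, and let $x_0,\dots,x_{n-2}\in\Sigma^H\cap B_r(z)$ be $\rho r$-independent, with
\[
N_{x_i}(50r)\le N_+,\qquad N_{x_i}(50r)-N_{x_i}(\delta r)\le\delta.
\]
Then $d(N_{x_0}(r),\frac12\N)<\eta$. Moreover, each $y\in S\cap B_r(z)$ lies within $\eta r$ of the affine span of the $x_i$, and satisfies $N_y(r/10)>N_{x_0}(r)-\eta$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples $u_k$ with $\delta_k\to0$. We normalize so that $r=1$, $x_0=0$, and the $x_i$ span a fixed subspace $L$. Set $v_k=u_k/\sqrt{H_0(1)}$. By doubling and subharmonicity, $v_k$ is bounded in $L^\infty\cap W^{1,2}(B_{22})$.

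By Proposition \ref{prop:known}(d), along a subsequence all the $N_{x_i}(1)$ tend to the same number $N$. Integrating \eqref{eq:N} over $(\delta_k,20)$, and using the bounds on $v_k$ inside $B_{\delta_k}(x_i)$, we obtain
\[
(x-x_i)\cdot\n v_k-Nv_k\to0\qquad\text{in }L^2(B_{10}).
\]
Taking differences gives $\n_Lv_k\to0$, and Proposition \ref{prop:known}(c) gives $V_0(10)\to0$. So Theorem \ref{thm:planar} applies on $B_{10}$. The limit $v$ has $\int_{\p B_1}v^2=1$, and hence $2N\in\N$.

Suppose that $y_k\in S(u_k)\cap B_2$ converge to $y$. By strong convergence, for each $s\in(0,1]$,
\[
\frac32\le N_{y_k}(s)\to\frac{s\int_{B_s(y)}|\n v|^2}{\int_{\p B_s(y)}v^2}.
\]
If $y\notin L$, the last quotient tends to $0$ or $1$ as $s\to0$. So $y\in L$, and the quotient equals $N$ for all $s$. All three conclusions therefore hold for large $k$, a contradiction.
\end{proof}

\section{Core estimates}\label{sec:core}

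\subsection{Harmonic approximation}

\begin{lemma}\label{lem:whitney}
In the standard setting, for $0<r<s\le R$,
\[
\int_{B_r}y_n^2|\n w|^2\le C(n,C_V/\theta)\frac{s^2}{(s-r)^2}\int_{B_s}w^2.
\]
\end{lemma}

\begin{proof}
Cover $B_r\sm\{y_n=0\}$ by balls $B_\rho(z)$, with $z\in B_r$ and $\rho=\frac18\min(|z_n|,s-r)$, so that the balls $B_{4\rho}(z)$ have bounded overlap. It suffices to show that $\rho^2\int_{B_\rho(z)}|\n w|^2\le C\int_{B_{4\rho}(z)}w^2$.

If $v>0$ on $B_{2\rho}(z)$, then $\cL w=0$ there, and this is Caccioppoli's inequality. Otherwise $|w|\ge6\rho$ at some point of $B_{2\rho}(z)$. The Lipschitz bound then shows that $\int_{B_{4\rho}(z)}w^2\ge c\rho^{n+2}$, while the left side is at most $C\rho^{n+2}$.
\end{proof}

It is essential that the constant in the next lemma depends on neither $\theta$ nor $C_V$.

\begin{lemma}\label{lem:harm}
In the standard setting, suppose that $0<E\le1$ and
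\[
\int_{B_R}\big(w^2+y_n^2|\n w|^2+A+y_n^2P\big)\le E.
\]
Let $\omega=E^{1/8}+E^{-1/2}\int_{B_R}P$ and $\kappa=\frac1{5(n+5)}$. For each $t\in(0,\frac14]$ there is a harmonic function $g$ on $\Psi(B_{R-t})$ with
\[
\|\tilde w-g\circ\Psi\|_{L^2(B_{R-t})}\le C(n)\,t^{-2}\omega^\kappa\sqrt E.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a standard cutoff, supported in $B_R$ and equal to $1$ on $B_{R-t/4}$. For $\xi=\varphi e_n$, \eqref{eq:inner} reads
\begin{equation}\label{eq:vert}
\int\big(\varphi_n(v_n^2-A+P)+2v_n\,a\n'v\cdot\n'\varphi-\varphi\cR_n\big)=0.
\end{equation}

\emph{Step 1: $w$ does not concentrate near $\{y_n=0\}$.} Let $\phi\in C^{0,1}_c(B_R)$. We add three identities: \eqref{eq:vert} with $\varphi=y_n^2\phi$; the identity
\[
-2\int\big(y_n\phi(v_n^2+A)+v\,\ba\n v\cdot\n(y_n\phi)\big)=0,
\]
which comes from \eqref{eq:outer}; and $\int\p_n(\phi v^2)=0$. The sum is
\[
\int\Big(\phi_n\big(q^2+y_n^2(P-A)\big)+2y_n\phi(P-2A)-2y_nq\,a\n'v\cdot\n'\phi-y_n^2\phi\cR_n\Big)=0.
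\]
Choose $\phi=\zeta\max(-\sigma,\min(y_n,\sigma))$ with $0<\sigma\le2$. The term $2y_n\phi P$ is nonnegative and can be dropped. We obtain
\[
\int_{\{|y_n|<\sigma\}}\zeta q^2\le C\sigma t^{-1}E.
\]

Let $z$ be the product of $w$ with a cutoff supported in $B_{R-t/4}$ and equal to $1$ on $B_{R-t/2}$. Then $\hat q=z-y_nz_n$ satisfies $\int_{\{|y_n|<\sigma\}}\hat q^2\le C\sigma t^{-2}E$. Summing over dyadic $\sigma$ gives $\int|y_n|^{-1/2}\hat q^2\le Ct^{-2}E$. Integration by parts gives $\int|y_n|^{-1/2}z\hat q=\frac54\int|y_n|^{-1/2}z^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:noncon}
\int_{B_{R-t/2}}|y_n|^{-1/2}w^2\le Ct^{-2}E.
\end{equation}

\emph{Step 2: bounds on $\mu$ and $\n w$.} Since $\|v\|_{L^2}\le C$, testing $\cL v=\mu$ and \eqref{eq:outer} with $\zeta$ gives $\int\zeta\,d\mu+\int\zeta|\n v|^2\le Ct^{-2}$. We have $\cL w=\mu-2\cH^{n-1}\mres\{y_n=0\}$, and $w=-|y_n|$ on the support of $\mu$. Hence
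\[
\int\zeta|y_n|^3d\mu=\int\ba\n w\cdot\n(\zeta y_n^2w)\le Ct^{-1}E,
\]
and H\"older's inequality yields
\begin{equation}\label{eq:mu}
\int\zeta|y_n|^j\,d\mu\le Ct^{-2}E^{j/3},\qquad j=1,2.
\end{equation}
With $\sigma=E^{1/2}$, we also have
\[
\int_{\{y_n=0\}}\zeta w\le\int_{\{0<y_n<\sigma\}}\big(\sigma^{-1}|\zeta w|+|\p_n(\zeta w)|\big)\le Ct^{-1}E^{1/4}.
\]
Therefore
\begin{equation}\label{eq:gradw}
\int\zeta\,\ba\n w\cdot\n w=\frac12\int w^2\cL\zeta+\int\zeta|y_n|\,d\mu+2\int_{\{y_n=0\}}\zeta w\le Ct^{-2}E^{1/4}.
\end{equation}

\emph{Step 3: $\cL\tilde w$ is small.} Let $\varphi\in C_c^\infty(B_{R-t/4})$. In \eqref{eq:vert}, substitute
\[
v_n^2-A=\tfrac12\cL v^2-2A,\qquad v^2=y_n^2+2y_n\tilde w+w^2,\qquad v_n\n'v=\n'\tilde w+w_n\n'v.
\]
The term $y_n^2$ contributes $\int\varphi_n=0$. The terms linear in $\tilde w$ add up to
\[
\int\big(y_n\tilde w\,\cL(\varphi_n)+2a\n'\tilde w\cdot\n'\varphi\big)=\int\tilde w\,\cL(y_n\varphi_n-2\varphi).
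\]
By \eqref{eq:gradw}, the remaining terms are bounded by
\[
C\|\varphi\|_{C^3}\int\zeta\big(w^2+|\n w|\sqrt A+A+P\big)\le Ct^{-1}\omega\sqrt E\,\|\varphi\|_{C^3}.
\]

Given $\psi\in C_c^\infty(B_{R-t/4})$, take $\varphi=-\frac12(\psi+y_n\psi_n)$. Then $y_n\varphi_n-2\varphi=\psi-\frac12y_n^2\psi_{nn}$. As $y_n|y_n|$ is $C^{1,1}$,
\[
\int\tilde w\,\cL(y_n^2\psi_{nn})=\int w\,\cL(y_n|y_n|\psi_{nn})=\int y_n|y_n|\psi_{nn}\,d\mu,
\]
and this is controlled by \eqref{eq:mu}. We conclude that
\begin{equation}\label{eq:almost}
\Big|\int\tilde w\,\cL\psi\Big|\le Ct^{-2}\omega\sqrt E\,\|\psi\|_{C^4}.
\end{equation}

\emph{Step 4: mollification.} Let $\lambda=\omega^{1/(n+5)}$. If $\lambda>t/10$, we can take $g=0$. Otherwise, let $f=\tilde w\circ\Psi^{-1}$, and let $f_\lambda$ be its mollification at scale $\lambda$. A cutoff in $y_n$ at height $\sigma=\lambda^{4/5}$ splits $f$ as $f_1+f_2$, with $f_1$ supported near $\{h=0\}$. On $\Psi(B_{R-t/2})$, \eqref{eq:noncon} and the hypothesis give
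\[
\|f_1\|_2\le Ct^{-1}\sigma^{1/4}\sqrt E,\qquad\|\n f_2\|_2\le C\sigma^{-1}\sqrt E.
\]
Thus $\|f-f_\lambda\|_2\le Ct^{-1}\lambda^{1/5}\sqrt E$ on $\Psi(B_{R-t})$. On the same set, \eqref{eq:almost} gives
\[
|\Delta f_\lambda|\le Ct^{-2}\lambda^{-n-4}\omega\sqrt E=Ct^{-2}\lambda\sqrt E.
\]
We obtain $g$ by subtracting from $f_\lambda$ the Newtonian potential of $\chi_{\Psi(B_{R-t})}\Delta f_\lambda$.
\end{proof}

\subsection{An inequality for the Weiss energy}

\begin{theorem}\label{thm:loj}
Let $(u,\chi)$ be a variational solution with $0\in\Sigma^H$ and $B_2\cc\W$. Then
\[
W_0(1)\le C\int_{B_2}\big(|x\cdot\n u-u|^2+|\n_Lu|^2\big)
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $L$ is any subspace of dimension $n-2$, and $C=C(n)$;
\item[(b)] $L=\{0\}$, $H_0(1)\ge c_0>0$, and $C=C(n,C_V,c_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Denote the integral on the right by $\delta^2$, and the norm of $L^2(B_2)$ by $\|\cdot\|$. Integrating \eqref{eq:H} over $(\frac74,2)$ gives
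\begin{equation}\label{eq:first}
W_0(1)+\int_{B_{7/4}}(1-\chi)\le C\|u\|\delta.
\end{equation}
Differentiating $u(s\cdot)/s$ in $s$ gives
\begin{equation}\label{eq:hom}
\|u-u(s\cdot)/s\|\le C(n,s)\,\delta\qquad\text{for }0<s<1.
\end{equation}
Suppose that the theorem fails. We then have a fixed $L$ and a sequence of solutions with $W_0(u_k;1)>k\delta_k^2$. By \eqref{eq:first}, $0<\delta_k=o(\|u_k\|)$.

\emph{Step 1: flatness.} Along a subsequence, $u_k/\|u_k\|$ converges in $L^2(B_1)$ to $|b\cdot x|$ for some $b\perp L$. In case (a), this is Theorem \ref{thm:planar} on $B_{7/4}$ with $N=1$. In case (b), $\|u_k\|$ lies between two positive constants, and we use \eqref{eq:first}, Proposition \ref{prop:known}(a) and Lemma \ref{lem:cones}. By \eqref{eq:hom} with $s=\frac12$, the convergence holds in $L^2(B_2)$, so $b\neq0$.

Choose $b_k\perp L$ minimizing $\|u_k-|b_k\cdot x|\|$. After a rotation, $b_k=\theta_ke_n$, where $\theta_k$ is comparable to $\|u_k\|$. We use the flat case of the standard setting with $\theta=\theta_k$, and often omit the index $k$. Both $\cE=\|w\|^2$ and $\hat\delta=\delta/\theta$ tend to zero.

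\emph{Step 2: energy bounds.} We claim that
\begin{equation}\label{eq:weighted}
\int_{B_{7/4}}x_n^2|\n w|^2\le C(\cE+\hat\delta^2).
\end{equation}
In case (b) this is Lemma \ref{lem:whitney}. In case (a) we have $L\subset\{x_n=0\}$, so $|x_n|\le\varrho$. With $\Pi=I-e_\vartheta\otimes e_\vartheta$, it follows that
\[
|x_n||\Pi\n w|\le C\big(|x\cdot\n v-v|+|\n_Lv|+|w|\big)\qquad\text{on }B_2.
\]
The function $w$ is subharmonic away from $\{x_n=0\}$. Apply Lemma \ref{lem:sub} on balls $B_r(z)$ with $r=|z_n|/20$ whose doubles have bounded overlap. Multiplying by $r^2$ and summing proves \eqref{eq:weighted}.

Next use \eqref{eq:cacc} with $\eta=((\frac74)^2-|x|^2)_+$. Here $\e=0$, and $\widetilde W=\theta^{-2}W_0$ is nonnegative and nondecreasing. Thus
\[
\theta^{-2}W_0(1)+\int_{B_{3/2}}(A+x_n^2P)\le C(\cE+\hat\delta^2).
\]
The left side exceeds $k\hat\delta^2$, so $\cE>0$ and $\hat\delta^2=o(\cE)$. By \eqref{eq:first}, $\int_{B_{3/2}}P\le C\hat\delta=o(\sqrt\cE)$.

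\emph{Step 3: a better two-plane solution.} Lemma \ref{lem:harm} now applies with $R=\frac32$, $t=\frac14$, $E=C\cE$ and $\omega\to0$. Along a subsequence, $\tilde w/\sqrt\cE$ therefore converges in $L^2(B_1)$ to a harmonic function $g$. By \eqref{eq:hom},
\[
\|\tilde w-\tilde w(s\cdot)/s\|\le C(n,s)\hat\delta=o(\sqrt\cE).
\]
So $g$ is one-homogeneous, say $g=b'\cdot x$, and the convergence holds in $L^2(B_2)$. Since $\|\n_L\tilde w\|\le\hat\delta$, we have $b'\perp L$. Finally,
\[
\big\|v-|x_n+\sqrt\cE\,b'\cdot x|\big\|\le\big\|\sgn(x_n)v-x_n-\sqrt\cE\,b'\cdot x\big\|=\|\tilde w-\sqrt\cE g\|=o(\sqrt\cE).
\]
This contradicts the choice of $b_k$.
\end{proof}

\section{The size of the degenerate set}\label{sec:deg}

\subsection{Exceptional frequencies}

\begin{lemma}\label{lem:count}
Let $T\subset\R^n$ be bounded. Suppose that for each $\rho\in(0,\frac14)$ there are sets $G_j\subset T$, $j\ge0$, such that:
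\begin{enumerate}
\item no ball of radius $\rho^j$ contains $n-1$ points of $G_j$ which are $\rho^{j+1}$-independent;
\item for each $x\in T$, the set $\{j:x\in G_j\}$ has upper density one.
\end{enumerate}
Then $\dim_\cH T\le n-3$, and $T=\varnothing$ if $n=2$.
\end{lemma}

\begin{proof}
If $n=2$, each $G_j$ is empty. Let $n\ge3$ and $\sigma>0$. Let $T_J$ consist of the $x\in T$ such that $x\notin G_j$ for at most $\sigma J$ indices $j<J$. Divide $T_J$ into at most $2^J$ classes, according to the set of these indices.

We cover each class successively at the scales $\rho^j$. A ball of radius $\rho^j$ can be replaced by $C\rho^{3-n}$ balls of radius $\rho^{j+1}$ if the class lies in $G_j$, and by $C\rho^{-n}$ such balls otherwise, where $C=C(n)$. So $T_J$ is covered by $C_T(2C\rho^{3-n-3\sigma})^J$ balls of radius $\rho^J$.

Choose $\rho$ with $2C\rho^\sigma\le\frac12$. The $(n-3+4\sigma)$-dimensional Hausdorff content of $T_J$ is then $O(2^{-J})$. By (2), $T\subset\bigcup_{J\ge J_0}T_J$ for every $J_0$. Hence $\cH^{n-3+4\sigma}(T)=0$.
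\end{proof}

\begin{proposition}\label{prop:except}
The set of $x\in\Sigma_z$ with $N_x(0+)\notin\{\frac32,2,\frac52,\dots\}$ has Hausdorff dimension at most $n-3$, and is empty if $n=2$.
\end{proposition}

\begin{proof}
Fix a compact set $K\subset\W$. We apply Lemma \ref{lem:count} twice. Each time, we take $G_j=\varnothing$ for $j<j_0$, where $100\rho^{j_0}<d(K,\p\W)$.

\emph{Frequencies outside $\frac12\N$.} For $\eta>0$, let $T$ consist of the $x\in\Sigma^H\cap K$ with $N_x(0+)\le1/\eta$ and $d(N_x(0+),\frac12\N)\ge2\eta$. Set
\[
G_j=\{x\in T:N_x(50\rho^j)-N_x(0+)\le\delta\}.
\]
For small $\delta\le\eta$, condition (1) follows from Lemma \ref{lem:span}. Each $x\in T$ lies in $G_j$ for all large $j$, so (2) holds. We then take the union over a sequence $\eta\to0$.

\emph{Frequency one.} Let $T=\{x\in\Sigma_z\cap K:N_x(0+)=1\}$. For $x\in T$, \eqref{eq:H} and Proposition \ref{prop:known}(c) give
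\[
rH_x'/H_x=2(N_x-1+V_x)\to0\qquad\text{as }r\to0.
\]
So $H_x$ decays more slowly than any power of $r$. If $W_x(r)=O(r^{2\gamma})$ for some $\gamma>0$, then \eqref{eq:cauchy} and $H_x(0+)=0$ would give $H_x(r)=O(r^{2\gamma})$. Therefore $W_x>0$ and
\begin{equation}\label{eq:slow}
\liminf_{r\to0}\frac{\log W_x(r)}{\log r}=0.
\end{equation}

For a small $\eta=\eta(n,\rho)$, set
\[
G_j=\{x\in T:W_x(4\rho^j)\le(1+\eta)W_x(\eta\rho^j)\}.
\]
The intervals $(\eta\rho^j,4\rho^j)$ have bounded overlap, and $W_x$ is nondecreasing. So the number of $j<J$ with $x\notin G_j$ is at most
\[
j_0+C(\eta,\rho)\log\frac{W_x(4\rho^{j_0})}{W_x(\eta\rho^J)}.
\]
By \eqref{eq:slow} this is $o(J)$ along a sequence $J\to\infty$, which proves (2).

Suppose that (1) fails for points $x_0,\dots,x_{n-2}\in G_j$, and rescale so that $\rho^j=1$. By \eqref{eq:W},
\[
\int_{B_4(x_i)}f_{x_i}^2\le C\big(W_{x_i}(4)-W_{x_i}(\eta)\big)+\eta^{n+2}W_{x_i}(\eta)\le C\eta W_{x_i}(1).
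\]
Let $L$ be spanned by the vectors $x_i-x_0$. Since $(x_i-x_0)\cdot\n u=f_{x_0}-f_{x_i}$, we have $|\n_Lu|^2\le C(n,\rho)\sum_if_{x_i}^2$. Choose $l$ so that $W_{x_l}(1)$ is largest. As $B_2(x_l)\subset B_4(x_i)$ for all $i$, Theorem \ref{thm:loj}(a) gives
\[
0<W_{x_l}(1)\le C(n,\rho)\,\eta\,W_{x_l}(1).
\]
This is impossible for small $\eta$.
\end{proof}

\subsection{The Naber--Valtorta procedure in codimension two}

Fix a compact set $K\subset\W$, and let $S_0=S\cap K$. Choose $r_0>0$ with $200r_0<d(K,\p\W)$, and $N_+$ with $N_x(100r_0)\le N_+$ on $S_0$. Put $k=n-2$.

\begin{theorem}\label{thm:NV}
If $n=2$, then $S_0$ is finite. If $n\ge3$, then $S_0$ is countably $\cH^k$-rectifiable, and for $0<s\le r\le r_0$ each set $S_0\cap B_r(z)$ can be covered by $C(n,N_+)(r/s)^k$ balls of radius $s$.
\end{theorem}

In the two lemmas below, $n\ge3$. For a finite measure $\mu$, let
\[
\beta_\mu^2(y,t)=\inf_L\,t^{-k-2}\int_{B_t(y)}d(x,L)^2\,d\mu(x),
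\]
where $L$ ranges over affine $k$-planes. We use two known results.

The first is the discrete Reifenberg theorem \cite[Theorem 3.4]{NV}. Let $B_{t_i}(x_i)\subset B_2$ be disjoint balls, and let $\mu=\sum t_i^k\delta_{x_i}$. If
\begin{equation}\label{eq:carleson}
\int_{B_\tau(p)}\int_0^\tau\beta_\mu^2(y,t)\frac{dt}t\,d\mu(y)\le J\tau^k
\end{equation}
for all $B_\tau(p)\subset B_2$, then $\mu(B_1)\le C(n)(1+\sqrt J)$. In \cite{NV} this is stated for $J$ below a dimensional constant. The general case follows by shrinking all the $t_i$ by a common factor, since the left side of \eqref{eq:carleson} is quadratic in $\mu$.

The second is the criterion of Azzam and Tolsa \cite{AT}. Let $T$ be a Borel set with $\cH^k(T)<\infty$, and let $\mu=\cH^k\mres T$. If $\int_0^1\beta_\mu^2(y,t)\frac{dt}t<\infty$ for $\mu$-a.e.\ $y$, then $T$ is countably $\cH^k$-rectifiable.

\begin{lemma}\label{lem:beta}
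If $\mu$ is a finite measure on $S_0$ and $t\le2r_0$, then
\[
\beta_\mu^2(y,t)\le C(n,N_+)\,t^{-k}\int_{B_t(y)}\cD_x(t)\,d\mu(x).
\]
\end{lemma}

\begin{proof}
Rescale so that $t=1$, and assume that $\mu(B_1(y))>0$. Choose $x_0\in S_0\cap B_1(y)$ such that $\cD_{x_0}(1)$ is at most the $\mu$-average of $\cD_x(1)$ over $B_1(y)$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of
\[
M=\frac1{H_{x_0}(1)}\int_{B_{18}(x_0)\sm B_4(x_0)}\n u\otimes\n u.
\]
Integrating \eqref{eq:twodir} with $e$ the first eigenvector gives
\[
(n-1)\lambda_2\ge\lambda_2+\dots+\lambda_n\ge N_{x_0}(1)-1\ge\tfrac12.
\]
Let $L$ be the plane through $x_0$ spanned by the last $n-2$ eigenvectors. For $x\in S_0\cap B_1(y)$, Proposition \ref{prop:known}(d) gives
\[
\lambda_2\,d(x,L)^2\le M(x-x_0)\cdot(x-x_0)\le C\big(\cD_x(1)+\cD_{x_0}(1)\big).
\]
It remains to integrate in $x$.
\end{proof}

\begin{lemma}\label{lem:pack}
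There is $\eta=\eta(n,N_+)>0$ with the following property. Let $r\le r_0$. Let $B_{t_i}(x_i)$ be finitely many disjoint balls with $x_i\in S_0\cap B_r(z)$, $t_i\le r$, and $N_{x_i}(50r)-N_{x_i}(t_i)\le2\eta$. Then $\sum t_i^k\le C(n)r^k$.
\end{lemma}

\begin{proof}
Let $\mu=\sum t_i^k\delta_{x_i}$, and let $\Theta<\infty$ be the supremum of $t^{-k}\mu(B_t(x_i))$ over all $i$ and $t\in[t_i,r]$. The total mass of $\mu$ is at most $C(n)\Theta r^k$. So $\mu(B_t(x_i))\le C(n)\Theta t^k$ for all $t\ge t_i$.

If $y$ is an atom and $\beta_\mu(y,t)\ne0$, then $B_t(y)$ contains another atom. By disjointness, $t_i<t$ for every $x_i\in B_t(y)$. For $\tau\le2r$, Lemma \ref{lem:beta} and Fubini's theorem thus bound the left side of \eqref{eq:carleson} by
\[
C\sum_{x_i\in B_{2\tau}(p),\ t_i<\tau}t_i^k\int_{t_i}^\tau\frac{\mu(B_t(x_i))}{t^k}\,\cD_{x_i}(t)\frac{dt}t\le C\eta\Theta^2\tau^k.
\]
Here we used $\int_{t_i}^\tau\cD_{x_i}(t)\frac{dt}t\le(\log20)(N_{x_i}(20\tau)-N_{x_i}(t_i))$.

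For $t\in[t_i,r]$, every ball of the family with center in $B_t(x_i)$ lies in $B_{2t}(x_i)$. Applying the rescaled Reifenberg theorem to these balls, we find that $\Theta\le C(n)+C(n,N_+)\sqrt\eta\,\Theta$. For small $\eta$, this gives $\Theta\le2C(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NV}]
Let $n=2$, and suppose that points $y\ne x$ of $S_0$ accumulate at $x\in S_0$. For $y$ close to $x$, Lemma \ref{lem:span} with $x_0=z=x$, $r=2|y-x|$ and $\eta=\frac14$ gives a contradiction. So the compact set $S_0$ is finite.

Let $n\ge3$ and fix $s$. Write $\#(T)$ for the least number of balls of radius $s$ needed to cover $T$. For $\bar N\le N_+$, let $\cM(\bar N)$ be the supremum of $(s/r)^k\#(T)$ over all $r\in[s,r_0]$, all $z$, and all $T\subset S_0\cap B_r(z)$ on which $N_y(50r)\le\bar N$. This number is finite, and it vanishes for $\bar N<\frac32$. We must bound $\cM(N_+)$ independently of $s$.

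Take $\eta$ from Lemma \ref{lem:pack}, a small $\rho=\rho(n)$ to be chosen, and $\delta\le\min(\rho,\eta)$ from Lemma \ref{lem:span}. Given $T$ and $r$ as above, define for $y\in T$
\[
r_y=\min\big(\{t\in[s,r]:N_y(t/10)\ge\bar N-2\eta\}\cup\{r\}\big).
\]
Vitali's lemma gives finitely many $y_i\in T$, with radii $r_i=r_{y_i}$, such that the balls $B_{r_i/10}(y_i)$ are disjoint and the sets $T_i=T\cap B_{r_i}(y_i)$ cover $T$. At most $C(n)$ of the $r_i$ equal $r$, and Lemma \ref{lem:pack} applies to the others. Hence $\sum r_i^k\le C(n)r^k$.

If $r_i\le50s/\delta$, then $\#(T_i)\le C(n,\delta)$. Otherwise $r_i>s$, and so $N_{y_i}(r_i/10)\le\bar N-2\eta$. In this case let
\[
T_i'=\{y\in T_i:N_y(\delta r_i)\ge\bar N-\delta\}.
\]
If $T_i'$ contained $n-1$ points which are $\rho r_i$-independent, Lemma \ref{lem:span} would give $N_{y_i}(r_i/10)>\bar N-\delta-\eta$, which is false. So $T_i'$ is covered by $C(n)\rho^{1-k}$ balls of radius $\rho r_i\geq s$. We cover $T_i\sm T_i'$ by $C(n,\delta)$ balls of radius $\delta r_i/50\geq s$. The resulting pieces are admissible in the definition of $\cM(\bar N-\delta)$. Summing over $i$, we obtain
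\[
\cM(\bar N)\le C(n)\rho\,\cM(\bar N)+C(n,\delta)\big(1+\cM(\bar N-\delta)\big).
\]
Choose $\rho$ with $C(n)\rho\le\frac12$. After at most $\lceil N_+/\delta\rceil$ iterations, we get $\cM(N_+)\le C(n,N_+)$.

In particular, $\mu=\cH^k\mres S_0$ is finite and satisfies $\mu(B_t(z))\le Ct^k$ for $t\le r_0$. By Lemma \ref{lem:beta} and Fubini's theorem,
\[
\int\int_0^{r_0}\beta_\mu^2(y,t)\frac{dt}t\,d\mu(y)\le C\int\int_0^{r_0}\cD_x(t)\frac{dt}t\,d\mu(x)<\infty.
\]
The criterion of Azzam and Tolsa now gives rectifiability.
\end{proof}

\section{Regularity at two-plane points}\label{sec:two}

\subsection{Uniqueness of blow-ups}

\begin{proposition}\label{prop:unique}
Every $x_0\in\Sigma^H\sm\Sigma_z$ has a neighborhood $U$ as in Theorem \ref{thm:main}(iii). In particular, $\Sigma^H\cap U\subset\Sigma_{**}$.
\end{proposition}

\begin{proof}
Write $H_{x_0}(0+)=9c^2$ with $c>0$, and let $\delta>0$ be small. Choose $r_0$, and then $U$, so that $H_x(r_0)\ge4c^2$ and $W_x(r_0)\le\delta$ for all $x\in\Sigma^H\cap U$. Fix such an $x$, and let $r_*=\inf\{r:H_x(r)>c^2\}$.

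For $r_*<r\le r_0/2$ and $\lambda\in(0,1)$, Theorem \ref{thm:loj}(b) and \eqref{eq:W} give
\[
W_x(\lambda r)\le W_x(r)\le C\big(W_x(2r)-W_x(\lambda r)\big)+C\lambda^{n+2}W_x(\lambda r),
\]
where $C=C(n,C_V,c)$. Fix $\lambda$ with $C\lambda^{n+2}\le\frac12$. Then $W_x(\lambda r)\le\frac{2C}{2C+1}W_x(2r)$. By iteration, there is $\gamma_1=\gamma_1(n,C_V,c)\in(0,1)$ such that
\[
W_x(r)\le C\delta(r/r_0)^{2\gamma_1}\qquad\text{for }r_*<r\le r_0.
\]
Summing \eqref{eq:cauchy} over dyadic radii gives $\sqrt{H_x(r)}\ge2c-C\sqrt\delta$ in the same range. For small $\delta$ this forces $r_*=0$.

By \eqref{eq:cauchy} again, $u_{x,r}$ converges in $L^2(\p B_1)$, at the rate $r^{\gamma_1}$, to a nonzero limit. Every blow-up at $x$ is a one-homogeneous variational solution with $\chi\equiv1$, by Proposition \ref{prop:known}(a) and (b). Lemma \ref{lem:cones} shows that the limit is $|b_x\cdot y|$ for some $b_x\neq0$. Interpolating with the Lipschitz bound on $\p B_1$, we obtain, with $\gamma=2\gamma_1/(n+1)$,
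\[
\big|u(y)-|b_x\cdot(y-x)|\big|\le C|y-x|^{1+\gamma}\qquad\text{for }|y-x|\le r_0.
\]

Shrink $U$ if necessary, and let $x,\bar x\in\Sigma^H\cap U$. Taking $y=\bar x$ gives $|b_x\cdot(\bar x-x)|\le C|\bar x-x|^{1+\gamma}$. Comparing the two expansions on $B_{|\bar x-x|}(\bar x)$ then gives $\min_\pm|b_x\pm b_{\bar x}|\le C|\bar x-x|^\gamma$. We choose the signs so that each $b_x$ is close to $b_{x_0}$. Whitney's extension theorem provides a $C^{1,\gamma}$ function with value $0$ and gradient $b_x$ at each $x\in\Sigma^H$ near $x_0$. Its zero set is the required hypersurface, and $\theta(x)=|b_x|$.
\end{proof}

\subsection{Analyticity when the slope differs from one}\label{sec:analytic}

In this subsection $\theta\in(0,\infty)\sm\{1\}$ is fixed. Constants may depend on $n$, $C_V$ and $\theta$, and $\e$ is small depending on the same quantities. The assumption $\theta\ne1$ enters only through the next lemma.

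\begin{lemma}\label{lem:vol}
In the standard setting, for $0<r<s\le R$,
\[
\int_{B_r}P\le C\int_{B_s}\big(A+(s-r)^{-2}w^2\big).
\]
\end{lemma}

\begin{proof}
We have $P\le C\chi_{\{v=0\}}$ a.e. By a covering argument, it suffices to prove that
\[
|\{v=0\}\cap B_\rho(z)|\le C\int_{B_{20\rho}(z)}(A+\rho^{-2}w^2)\qquad\text{whenever }B_{20\rho}(z)\subset B_R.
\]
We rescale and translate horizontally so that $\rho=1$ and $z'=0$. Let $\sigma>0$ be a small constant, chosen below. By the Lipschitz bound, the estimate is trivial unless $|w|\le\sigma$ on $B_{19}(z)$, so we assume this. The set $Z=\{v=0\}\cap\overline{B_{18}(z)}$ then lies in $\{|y_n|\le\sigma\}$. We may assume that it meets $B_1(z)$, so $|z_n|\le2$. Define
\[
f(y')=\max\Big(-\sigma,\ \max_{p\in Z}\,(p_n-|y'-p'|)\Big),\qquad U=\{|y'|<2,\ f(y')<y_n<10\}.
\]
The function $f$ is $1$-Lipschitz and $|f|\le\sigma$. So $U\subset B_{13}(z)$ is star-shaped with respect to $B_1(8e_n)$. In $U$ we have $v>0$, and hence $\cL v=0$. Integration along vertical lines shows that the mean $\bar s$ of $v_n$ over $U$ is $1+O(\sigma)$.

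By Bogovskii's theorem on such domains \cite[Lemma III.3.1]{G}, there is $\xi\in W^{1,2}_0(U;\R^n)$ with $\dvg\xi=v_n-\bar s$ and $\|D\xi\|_2\le C(n)\|v_n-\bar s\|_{L^2(U)}$. Since $v_{nn}=-\dvg'(a\n'v)$,
\[
\int_U(v_n-\bar s)^2=\int_Uv_n\dvg\xi=\int_U\big(\n'v\cdot\p_n\xi'-a\n'v\cdot\n'\xi^n\big).
\]
Hence $\int_U(v_n-\bar s)^2\le C\int_UA$.

The graph of $f$ is a null set, so almost every $y\in Z\cap B_1(z)$ satisfies $-\sigma\le y_n<f(y')$. For such $y$, let $p\in Z$ attain the maximum defining $f(y')$, and set $d=p_n-y_n$. Then $|y'-p'|<d\le2\sigma$ and $f(y')\le y_n+d$. It follows that $B_d(y+4de_n)\subset U$. We claim that, if $\sigma$ and $\e$ are small,
\begin{equation}\label{eq:claim}
\int_{B_{6d}(y)}\big(A+\chi_U(v_n-\bar s)^2\big)\ge c\,d^n.
\end{equation}
Given the claim, Vitali's lemma yields $|Z\cap B_1(z)|\le C\int_{B_{20}(z)}A$, as required.

Suppose that \eqref{eq:claim} fails along a sequence with $c,\sigma,\e\to0$. Rescale $B_{6d}(y)$ to $B_6$, and rescale $u$ correspondingly about $\Psi(y)$. The rescaled coordinate maps tend to the identity in $C^1$. By Proposition \ref{prop:known}(a), we obtain a limiting variational solution $(\bar u,\bar\chi)$ on $B_6$. The function $\bar u$ depends only on $x_n$, vanishes for $x_n=0$ and $x_n=1$, and satisfies $\bar u_n=\theta$ on $B_1(4e_n)$. Being convex and nonnegative, it vanishes for $0\le x_n\le1$.

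By \eqref{eq:stat}, $\bar u_n^2-\bar\chi$ is independent of $x_n$. It equals $\theta^2-1$ on $B_1(4e_n)$, and it takes values in $\{0,-1\}$ for $0<x_n<1$. This contradicts $\theta\notin\{0,1\}$.
\end{proof}

\begin{lemma}\label{lem:energy}
In the standard setting with $1\le R\le\frac32$, let $\cE=\int_{B_R}w^2$. Then for $0<t\le\frac14$ and $0<r\le\frac12$,
\[
\int_{B_{R-t}}(y_n^2|\n w|^2+A+P)\le Ct^{-4}\cE,\qquad\int_{B_r}w^2\le Cr^{n+1}\cE.
\]
\end{lemma}

\begin{proof}
Set
\[
I(r)=\int_{B_r}|y|^{-n-2}(y\cdot\n w-w)^2,\qquad G(r)=\int_{B_r}|y|^{1-n}(A+P).
\]
The function $G$ is bounded, since $A$ and $P$ are. In \eqref{eq:mono} we have $X-q=y\cdot\n w-w$, and $|X-Y|\le C\e|y|^2\sqrt A$ because $a(0)=I$. Using $2(X-q)(Y-q)\ge(X-q)^2-(X-Y)^2$ and integrating from $0$, we obtain
\[
\widetilde W(r)\ge I(r)-C\e G(r).
\]

Let $r<s\le\min(2r,R)$. Insert the last bound in \eqref{eq:cacc}, with $\eta$ decreasing from $1$ to $0$ on the middle third of $(r,s)$. Then use Lemma \ref{lem:whitney} across the outer third and Lemma \ref{lem:vol} across the inner third. This gives
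\begin{equation}\label{eq:star}
r^nI(r)+\int_{B_r}(A+P)\le\frac{Cs^2}{(s-r)^4}\int_{B_s}w^2+C\e s^nG(s).
\end{equation}

Put $\cE'=\cE+\e G(\frac34)$. By \eqref{eq:star}, $I(\frac12)\le C\cE'$. The $r$-derivative of $w(r\cdot)/r$ has norm at most $r^{-1}\sqrt{I(r)}$ in $L^2(B_1)$. Hence
\begin{equation}\label{eq:log}
r^{-n-2}\int_{B_r}w^2\le C|\log r|^2\cE'\qquad\text{for }r\le\tfrac12.
\end{equation}
By \eqref{eq:star} with $s=2r$, we get $r^{-n}\int_{B_r}(A+P)\le C|\log r|^2\cE'$ for $r\le\frac14$. Summing over dyadic annuli gives $G(\frac14)\le C\cE'$. One more application of \eqref{eq:star} yields
\[
G(r)\le C(s-r)^{-4}\cE+C\e G(s)\qquad\text{for }\tfrac34\le r<s\le R.
\]

Take $C\e\le\frac1{32}$, and iterate along the radii $R-2^{-j}(R-r)$. Since $G$ is bounded, we find that $G(r)\le C(R-r)^{-4}\cE$. Together with Lemma \ref{lem:whitney}, this is the first assertion. It also gives $\cE'\le C\cE$, so the second assertion follows from \eqref{eq:log}.
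\end{proof}

\begin{theorem}\label{thm:eps}
Let $\theta\in(0,\infty)\sm\{1\}$. There is $\delta=\delta(n,C_V,\theta)>0$ with the following property. If $(u,\chi)$ is a variational solution on $B_2$ with constant $C_V$, and
\[
0\in\Sigma^H,\qquad\int_{B_2}(u/\theta-|x_n|)^2\le\delta,
\]
then $u=\theta|h|$ on $B_{1/2}$, where $h$ is harmonic and $|\n h-e_n|\le\frac12$.
\end{theorem}

\begin{proof}
Fix a small $\e>0$ for which the preceding lemmas hold.

\emph{Step 1: one correction.} Consider the standard setting with $1\le R\le\frac32$. Let $0<t\le\frac1{20}$, and suppose that $\cE=\int_{B_R}w^2\le ct^4$ for a small $c$. If $\cE=0$, we take $g=0$ below. Otherwise, by Lemma \ref{lem:energy} we can apply Lemma \ref{lem:harm} on $B_{R-t}$, with $E=Ct^{-4}\cE$ and $\omega\le2E^{1/8}$. We obtain a harmonic $g$ on $\Psi(B_{R-2t})$ such that
\[
\int_{B_{R-2t}}(\tilde w-g\circ\Psi)^2\le Ct^{-12}\cE^{1+\kappa/4}.
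\]
For $r\le\frac12$, the mean value property and the second assertion of Lemma \ref{lem:energy} give
\[
g(0)^2\le Cr\cE+Cr^{-n}t^{-12}\cE^{1+\kappa/4}.
\]
With $\kappa'=\kappa/(4n+4)$ and $r=\frac12\cE^{\kappa'}$, this becomes $g(0)^2\le Ct^{-12}\cE^{1+\kappa'}$.

Let $\zeta$ be a cutoff supported in $\Psi(B_{R-3t})$ and equal to $1$ on $\Psi(B_{R-4t})$, with $|D^j\zeta|\le C_jt^{-j}$. Set
\[
\hat h=h+\zeta\,(g-g(0)).
\]
Then $\hat h(0)=0$, and interior estimates for $g$ give $\|\hat h-h\|_{C^8}\le Ct^{-M}\sqrt\cE$ for some $M=M(n)\ge2$.

Suppose that $\hat h$ is $\e$-admissible and that $\|\hat h-h\|_{C^8}\le ct$. By Lemma \ref{lem:coord}, $\Psi_{\hat h}(B_{R-5t})\subset\Psi_h(B_{R-4t})$. On the latter set $\hat h$ is harmonic, and a.e.
\[
\big|u/\theta-|\hat h|\big|\le\big|\sgn(h)\,u/\theta-\hat h\big|=\big|\tilde w\circ\Psi_h^{-1}-g+g(0)\big|.
\]
So $\hat h$ and $R-5t$ are again in the standard setting, and the new excess satisfies
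\[
\hat\cE\le Ct^{-12}\cE^{1+\kappa'}.
\]

\emph{Step 2: iteration.} Let $R_k=1+2^{-k-1}$ and $t_k=2^{-k}/20$, so that $R_{k+1}=R_k-5t_k$. Start from $h_0=x_n$, for which $\cE_0\le\delta$. Fix $Q$ with $Q^{\kappa'}\ge2^{12}$ and $Q^{1/2}\ge2^{M+1}$. We claim that, for small $\delta$, Step 1 can be repeated indefinitely and $\cE_k\le Q^{-k}\delta$.

Assume this up to index $k$. Then $\cE_k\le ct_k^4$, and
\[
\|h_{j+1}-h_j\|_{C^8}\le Ct_j^{-M}Q^{-j/2}\sqrt\delta\le C\sqrt\delta\,t_j\qquad\text{for }j\le k.
\]
For small $\delta$, independent of $k$, the function $h_{k+1}$ is therefore $\e$-admissible and Step 1 applies. It gives
\[
\cE_{k+1}\le C2^{12k}Q^{-k\kappa'}\delta^{\kappa'}\cE_k\le\cE_k/Q,
\]
which proves the claim.

The $h_k$ converge in $C^8$ to a function $h$ with $\|h-x_n\|_{C^8}\le\e$. Each set $\Psi_{h_k}(B_{R_k})$ contains $B_{1/2}$. So $h$ is harmonic on $B_{1/2}$, and $\cE_k\to0$ gives $u=\theta|h|$ there.
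\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:unique} gives $\Sigma^H=\Sigma_z\cup\Sigma_{**}$ and (iii). It also shows that $\Sigma_{**}$ is relatively open in $\Sigma^H$, so $\Sigma_z$ is relatively closed.

Part (ii) is Proposition \ref{prop:except}. It implies that $\cH^{n-2}(\Sigma_z\sm S)=0$, so (i) follows from Theorem \ref{thm:NV}.

For (iv), apply Theorem \ref{thm:eps} to $u_{x,r}$, with $\theta=\theta(x)$ and $r$ small.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \cite[Corollary 8.4]{KW}, the set $\p\{u>0\}\sm(\p^*\{u>0\}\cup\Sigma^H)$ has Hausdorff dimension at most $n-3$, and is empty when $n=2$. The first assertion thus follows from Theorem \ref{thm:main}. In particular, $\p^*\{u>0\}\cup\Sigma_{**}$ has full $\cH^{n-1}$-measure in the free boundary. The density of $\Delta u$ in Theorem \ref{thm:KW} is positive on this set, which proves the second assertion.
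\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limits}]
By \cite[Theorems 1.3 and 1.4]{KW}, the pair $(u,\chi_{\{u>0\}})$ is locally a variational solution, and $\theta\le1$ at $\cH^{n-1}$-a.e.\ point of $\Sigma_{**}$. So Theorem \ref{thm:main} and Corollary \ref{cor:main} apply. If $\theta(x)>1$ at some $x\in\Sigma_{**}$, then $u=|h|$ near $x$ by Theorem \ref{thm:main}(iv). We would then have $\theta=|\n h|>1$ on a piece of hypersurface contained in $\Sigma_{**}$, a contradiction.
\end{proof}

\end{document}
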